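\documentclass[11pt]{amsart}
\usepackage[left=1.5in,right=1.5in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\oo}{\mathtt{o}}
\DeclareMathOperator{\dist}{dist}

\title[A continuum of Aubry classes]{A continuum of Aubry classes in an analytic mechanical system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct real-analytic potentials on tori for which the quotient Aubry set of the mechanical Lagrangian contains a cube of any prescribed dimension. This gives a negative answer to Mather's question whether the quotient Aubry set of a smooth Tonelli Lagrangian is totally disconnected. With $C^\infty$ potentials, every non-empty finite-dimensional compact metric space occurs. We also answer a question of Fathi: there is an analytic vector field whose chain recurrent set is not contained in the Aubry set of its Ma\~n\'e Lagrangian.
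\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and the main results}

Close to a resonance of multiplicity $n$, a nearly integrable convex Hamiltonian is approximated, after averaging and rescaling, by a mechanical system
\begin{equation}\label{mech}
G=\frac12\langle Ay,y\rangle-V(x),\qquad (x,y)\in\T^n\times\R^n .
\end{equation}
For $n=2$, Cheng \cite{Ch} described the Aubry and Ma\~n\'e sets of \eqref{mech} around the flat of its $\alpha$-function and used them to cross double resonance. Resonances of higher multiplicity were crossed in \cite{CX}. Such constructions depend on the way in which an Aubry set splits into Aubry classes. In a generalized transition chain, for instance, Arnold's mechanism appears as a connection between two parts of the Aubry set which lie in disjoint domains. For a generic potential the number of Aubry classes is finite for every cohomology class, by the theorem of Bernard and Contreras \cite{BC}, which is one of the tools of \cite{Ch}. Mather asked whether smoothness, without any genericity, already keeps the classes apart. We show that even analyticity does not.

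Let $L$ be a Tonelli Lagrangian on a closed connected manifold $M$, and let $\eta_c$ be a closed $1$-form of class $c\in H^1(M,\R)$. Following \cite{M93}, put
\begin{equation}\label{barrier}
h_c^\infty(x,x')=\liminf_{T\to\infty}\ \inf_{\substack{\xi(0)=x\\ \xi(T)=x'}}\int_0^T\big(L(\xi,\dot\xi)-\eta_c(\dot\xi)+\alpha(c)\big)\,dt .
\end{equation}
On the Aubry set $\A(c)=\{x:h_c^\infty(x,x)=0\}$ one has the pseudo-metric
$$
d_c(x,x')=h_c^\infty(x,x')+h_c^\infty(x',x).
$$
An Aubry class is a maximal set of points at distance zero from each other. The classes form a compact metric space $\bar\A(c)$, the quotient Aubry set. Mather's problem (see \cite{M03,M04} and the introduction of \cite{FFR}) asks: \emph{is $\bar\A(c)$ totally disconnected whenever $L$ is of class $C^\infty$?} Our first result answers it within the systems \eqref{mech}, with $A$ equal to the identity.

\begin{theo}\label{thmA}
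For every $m\ge1$ there exist $n$, a real-analytic function $V:\T^n\to\R$ and a class $c\in H^1(\T^n,\R)$ such that, for
\begin{equation}\label{mechL}
L=\frac12|\dot x|^2+V(x),
\end{equation}
the space $\bar\A(c)$ contains a subset homeomorphic to $[0,1]^m$.
\end{theo}

Replacing $(V,c)$ by $(\epsilon^2V,\epsilon c)$ only multiplies $d_c$ by $\epsilon$. So the examples can be taken as close to integrable as one likes. In the smooth category we can say exactly which spaces occur.

\begin{theo}\label{thmB}
For a non-empty compact metric space $E$ the following are equivalent:
\begin{enumerate}
\item $E$ has finite topological dimension;
\item $E$ is homeomorphic to a quotient Aubry set of a Tonelli Lagrangian;
\item $E$ is homeomorphic to a quotient Aubry set of a Lagrangian \eqref{mechL} with $V\in C^\infty(\T^n)$, for some $n$.
\end{enumerate}
\end{theo}

A vector field $X$ on a closed Riemannian manifold has the Ma\~n\'e Lagrangian $L_X=\frac12|v-X(x)|^2$. Fathi asked whether, for smooth $X$, the Aubry set $\A(0)$ of $L_X$ contains the chain recurrent set of $X$; see Problem 1 of \cite{AIM}.

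\begin{theo}\label{thmC}
There is a real-analytic vector field $X$ on a closed manifold with a chain recurrent point which does not belong to the Aubry set $\A(0)$ of $L_X$, whatever the Riemannian metric.
\end{theo}

The known positive answers to Mather's problem are of Sard type. Mather \cite{M03} proved total disconnectedness in dimension two, and for geodesic flows in dimension three. Fathi, Figalli and Rifford \cite{FFR} treated sufficiently smooth Lagrangians in dimension at most three, and, in any dimension, Aubry sets consisting of equilibria or of periodic orbits. They also answered Fathi's question affirmatively in low dimensions. Sorrentino \cite{So} obtained related results, which cover smooth systems \eqref{mechL} at the class $c=0$. In the other direction, Mather \cite{M04} constructed, for each finite $r$, a $C^r$ Lagrangian whose quotient Aubry set is an interval. The dimension grows with $r$, and the examples cannot be made $C^\infty$. To our knowledge both questions have remained open in the smooth and analytic classes. By \cite{BC} our potentials are exceptional, so they do not conflict with the generic results on diffusion. The dimension $n$ which we obtain is very large.

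Examples of finite smoothness come from a potential which behaves like a fixed power of the distance to a Whitney arc $\Gamma$ \cite{W35}. No smooth function behaves in this way, so we let the dynamics produce the same effect. A coordinate $s$ is left unchanged by the flow, while the other coordinates repeatedly test whether $s\in\Gamma$, by expanding a copy of $s$. If $s$ is at distance $\delta$ from $\Gamma$, a test fails within time about $\delta^{-1}$, unless the orbit is pushed by about $\delta^{20}$. These exponents do not depend on the Hausdorff dimension of $\Gamma$, which we can therefore choose larger.

The main difficulty is that the Aubry set is closed. If longer and longer tests were simply run one after another, it would contain orbits on which a test never ends, and along those $s$ could be moved at no cost. For this reason every step of a test is interrupted by shorter tests, which borrow the same register and then restore it. The idea of a recursion which restarts at small scales from every configuration is due to Hooper \cite{Ho}. Undoing a computation to restore its workspace goes back to Bennett \cite{Bn}, and the encoding of stacks by affine maps to Moore \cite{Mo}. The use of Nash's theorem to embed a flow in a mechanical system is taken from Tao \cite{Ta}.

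The arc is constructed in Section 2 and the test in Section 3. In Section 4 we realize the test by an analytic flow, compute the Aubry classes and prove Theorem \ref{thmC}. Theorems \ref{thmA} and \ref{thmB} are proved in Section 5.

\section{A self-similar Whitney arc}

Fix $m\ge1$. The integer $b$ below only has to exceed an absolute constant, which is specified in Section 3.3. The letter $C$ denotes positive constants which may depend on $b$ and $m$, and later on the flow.

\begin{lem}\label{arc}
For every large integer $b$ there are $N\ge b^{23}$ orientation-preserving similarities $f_1,\dots,f_N$ of $\R^{24}$, of ratio $1/b$, and a curve $\gamma:[0,1]\to\R^{24}$ with $\gamma(0)=0$, such that
\begin{equation}\label{self}
\gamma\Big(\frac{a-1+\tau}N\Big)=f_a(\gamma(\tau)),\qquad 1\le a\le N,\quad 0\le\tau\le1,
\end{equation}
and, with $D=\log N/\log b\ge23$,
\begin{equation}\label{snow}
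C^{-1}|\tau-\tau'|^{1/D}\le|\gamma(\tau)-\gamma(\tau')|\le C|\tau-\tau'|^{1/D}.
\end{equation}
\end{lem}

\begin{proof}
Write $x=(x_1,x')$ and let $\Delta=\{|x'|\le\frac1{10}\min(x_1,1-x_1)\}$, a double cone with vertices $0$ and $e_1$. Choose a self-avoiding path $p_0=0,p_1,\dots,p_N=e_1$ along the edges of the grid $b^{-1}\Z^{24}$ as follows. Outside the ball of radius $1/50$ about $e_1/2$ it follows the $x_1$-axis. Inside this ball it runs, row by row, through all grid points of a cube of fixed small size. Then $N$ is at least a fixed multiple of $b^{24}$, so $N\ge b^{23}$ for large $b$.

Let $f_a$ be an orientation-preserving similarity taking $0,e_1$ to $p_{a-1},p_a$. For large $b$ all the cones $\Delta_a=f_a(\Delta)$ lie in $\Delta$. Equation \eqref{self} then defines a contraction on the space of continuous curves in $\Delta$ from $0$ to $e_1$. Let $\gamma$ be its fixed point.

If $|\tau-\tau'|\le N^{-j}$, the two parameters lie in the same or in adjacent intervals of generation $j$, so $|\gamma(\tau)-\gamma(\tau')|\le2b^{-j}$. This gives the upper bound.

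For the lower bound, by \eqref{self} we may assume that $\tau,\tau'$ lie in different intervals of the first generation. Each $\Delta_a$ lies within $1/(20b)$ of its edge. Hence non-consecutive cones are at distance at least $1/(2b)$, which settles the case of non-adjacent intervals. Likewise $\Delta_2,\dots,\Delta_N$ are at distance at least $1/(2b)$ from $0$. Applying powers of $f_1$, we get $|\gamma(\tau)|\ge\tau^{1/D}/C$, and there is a similar estimate at the other end point. Two consecutive cones meet at $p_a$ with an angle of more than $70^\circ$ between them. So for adjacent intervals
$$
|\gamma(\tau)-\gamma(\tau')|\ge\tfrac12\big(|\gamma(\tau)-p_a|+|\gamma(\tau')-p_a|\big),
$$
and the estimates at the end points finish the proof.
\end{proof}

From now on $\gamma:[0,1]^m\to\R^d$, $d=24m$, denotes the product of $m$ copies of this curve, and $\Gamma$ its image. Inequality \eqref{snow} remains valid. The set $\mathcal D=\{1,\dots,N\}^m$ is called the set of \emph{digits}. For $a\in\mathcal D$ let $f_a$ be the corresponding product map. It is a similarity of ratio $1/b$, and $\Gamma=\bigcup_af_a(\Gamma)$. We put
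$$
s^-=\gamma(0,\dots,0)=0,\qquad s^+=\gamma(1,0,\dots,0),
$$
and fix $\rho$ such that $\Gamma\subset\{|s|\le\rho/2\}$.

\begin{lem}\label{whitney}
There is $u\in C^{22}(\R^d,\R^m)$ such that $u\circ\gamma=\mathrm{id}$ and
$$
|Du(s)|\le C\dist(s,\Gamma)^{21}\qquad\text{for }|s|\le\rho+1 .
$$
\end{lem}

\begin{proof}
By \eqref{snow}, $|\gamma^{-1}(s)-\gamma^{-1}(s')|\le C|s-s'|^{23}$ on $\Gamma$. Whitney's extension theorem \cite{W34} extends $\gamma^{-1}$ to a $C^{22}$ map whose derivatives of orders $1,\dots,22$ vanish on $\Gamma$. The estimate follows from Taylor's formula.
\end{proof}

\section{A recursive test for the points of $\Gamma$}

\subsection{The instructions}
A \emph{stack} is an infinite word in the alphabet $\mathfrak A=\{\oo,+,-\}\sqcup\mathcal D$. To push a letter is to add it at the beginning of the word, and to pop is to remove the first letter. Along a sequence of such operations, the \emph{height} of the stack is the number of letters pushed minus the number popped.

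A \emph{configuration} consists of three stacks $S_0,S_1,S_2$, a register $x\in\R^d$, a parameter $s\in\R^d$, and one of the ten control states
$$
\mathsf O_i^\sigma,\quad \mathsf R_i,\quad \mathsf T_i,\quad \mathsf B_i\qquad(i\in\{0,1\},\ \sigma\in\{+,-\}).
$$
Put $\mathcal D_0=\{\oo\}$ and $\mathcal D_1=\mathcal D$. Let $F_\oo(x)=x/b$, and $F_a=f_a^{-1}$ for $a\in\mathcal D$. In the following list $j=1-i$ and $a\in\mathcal D_i$, and each choice of $i,\sigma,a$ counts as a separate instruction.

\begin{description}
\item[Open] In state $\mathsf O_i^\sigma$. Push $\sigma$ on $S_i$. If $i=1$, replace $x$ by $x+s$. Go to $\mathsf R_i$.
\item[Rise] In state $\mathsf R_i$, if $S_j$ begins with $\oo\oo$. Pop these two letters, push $\oo$ on $S_i$ and $a$ on $S_2$, and replace $x$ by $F_a(x)$. Go to $\mathsf O_j^+$.
\item[Turn] In state $\mathsf R_i$, if $S_j$ does not begin with $\oo\oo$. Go to $\mathsf T_i$.
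\item[Pause] In state $\mathsf T_i$, if $S_i$ begins with $\oo$. Go to $\mathsf O_j^-$.
\item[Fall] In state $\mathsf B_i$, if $S_i$ begins with $\oo$ and $S_2$ with $a$. Pop these two letters, push $\oo\oo$ on $S_j$, and replace $x$ by $F_a^{-1}(x)$. Go to $\mathsf T_i$.
\item[Close] In state $\mathsf T_i$, if $S_i$ begins with $\sigma$ and $S_j$ with $\oo$. Pop $\sigma$. If $i=1$, replace $x$ by $x-s$. Go to $\mathsf R_j$ if $\sigma=+$, and to $\mathsf B_j$ if $\sigma=-$.
\end{description}

Each of these instructions is allowed only if $|x|\le\rho$ and $|s|\le\rho$. None of them changes $s$. The only free choice is that of the digit in a rise with $i=1$.

Let $z_s$ denote the configuration with state $\mathsf O_1^+$, all three stacks equal to $\oo\oo\oo\cdots$, register $0$ and parameter $s$. We add one more instruction, which is needed only for Theorem \ref{thmC}.
\begin{description}
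\item[Reset] Allowed only at $z_{s^+}$. Add $s^--s^+$ to the parameter.
\end{description}

We regard configurations as points of a Euclidean space $\R^\mu$. The control state is coded by an integer, and a stack $a_1a_2\cdots$ by
$$
y=\sum_{\nu\ge1}4^{-\nu}e_{a_\nu}\in\R^{\mathfrak A}.
$$
Pushing $a$ is then the map $y\mapsto(y+e_a)/4$. We use the maximum of the norms of the components, with the sup norm on $\R^{\mathfrak A}$. Two words which first differ in place $\nu$ are at distance at least $\frac234^{-\nu}$. Each instruction $\kappa$ is now an affine map $g_\kappa$ of $\R^\mu$ with positive determinant, together with the compact set $K_\kappa$ of configurations at which it is allowed.

\begin{defi}
A \emph{run} is a sequence $(\kappa_t,z_t)$ with $z_t\in K_{\kappa_t}$ and $z_{t+1}=g_{\kappa_t}z_t$. A finite sequence of instructions is \emph{admissible} if it contains no reset and can be executed from some control state and some three stacks, when the conditions on $x$ and $s$ are ignored.
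\end{defi}

\subsection{Calls and tests}
A visit to the state $\mathsf O_i^\sigma$ starts a \emph{call of type $i$}. Its \emph{size} is the number, possibly infinite, of letters $\oo$ at the beginning of $S_{1-i}$. A fall undoes a rise, and a close undoes an open. The opens and rises which have not yet been undone are said to be \emph{pending}.

\begin{lem}\label{call}
In an admissible sequence, a call of size $n$, $1\le n<\infty$, proceeds as follows. It opens and rises $\lfloor n/2\rfloor$ times, making a call of the other type and of size $h$ after the $h$-th rise. It then turns and undoes these rises in reverse order, making a call of size $h$ before undoing the $h$-th. Finally it closes.

The call takes at most $5^n$ steps and restores the stacks and the register. At each moment at most $2n$ of its instructions, including those of the inner calls, are pending. Its effect up to that moment on the stacks and the register is that of the pending instructions.
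\end{lem}

\begin{proof}
We use induction on $n$. After the $h$-th rise, $S_i$ begins with exactly $h$ letters $\oo$, followed by the sign pushed at the opening. So the inner call has size $h\le n/2$. It restores the stacks, and its own sign returns control to the right place. The stack $S_2$ forces each fall to use the letter of the matching rise. This gives the description.

The number of steps is at most $3+\sum_{1\le h\le n/2}(3+2\cdot5^h)\le5^n$. At most $n/2+n/4+\cdots\le n$ rises and at most $1+\log_2n\le n$ opens are pending.
\end{proof}

A call of size at least $2h$, finite or not, behaves exactly as a call of size $2h$ until the end of the inner call which follows its $h$-th rise.

\begin{lem}\label{exist}
For every $s\in\Gamma$ there is an infinite run without reset which starts at $z_s$.
\end{lem}

\begin{proof}
Choose digits $a_1,a_2,\dots$ with $s\in f_{a_1}\cdots f_{a_h}(\Gamma)$ for all $h$. Let every call of type $1$ use $a_h$ at its $h$-th rise. The initial call has infinite size and rises for ever, and all other calls are described by Lemma \ref{call}.

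It remains to check that $|x|\le\rho$, which we do by induction on the depth of nesting. The rises of a call of type $0$ only contract $x$. Suppose that a call of type $1$ opens with register $x'$. After $h$ rises its register is within $b^h|x'|$ of $\Gamma$. For the initial call $x'=0$. Any other call of type $1$ has a finite size $n\ge1$, and is made by a call of type $0$ with $n$ pending rises. Hence $|x'|\le b^{-n}\rho$, and $b^h|x'|\le\rho/2$ because $h\le n/2$.
\end{proof}

\begin{defi}
A \emph{test of depth $J$} is a stretch of an admissible sequence which begins with the opening of a call of type $0$ and size at least $4J$, and ends with the $J$-th rise of the inner call which follows its $2J$-th rise.
\end{defi}

By Lemma \ref{call}, a test acts on the register by
\begin{equation}\label{test}
x\mapsto f_{a_J}^{-1}\cdots f_{a_1}^{-1}\big(s+b^{-2J}x\big)
\end{equation}
for some digits $a_1,\dots,a_J$. At most $8J$ of its instructions are pending at any moment. The next lemma says that tests cannot be avoided, whatever the initial contents of the stacks.

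\begin{lem}\label{forced}
There is an absolute constant $C_1$ with the following property. Let $J\ge1$, and follow an admissible sequence until it either ends or completes a test of depth $J$. This takes at most $C_1^J$ steps, and meanwhile the height of each stack changes by at most $C_1J$.
\end{lem}

\begin{proof}
Put $n=8J$, and say that a call is large if its size is at least $n$. A large call of type $0$ begins a test. A large call of type $1$ makes, after its $4J$-th rise, a call of type $0$ and size $4J$, which begins a test. In both cases the test is completed within $5^n$ steps, and the heights change by $O(n)$, by Lemma \ref{call}. So it is enough to bound the part of the sequence before the first large call. In this part every call which is opened takes at most $5^n$ steps, changes the heights by $O(n)$ and restores them.

We divide this part into phases. A phase ends at a close whose matching open does not belong to the sequence. If the sequence begins in a state $\mathsf O_i^\sigma$, we first let that call finish. Outside the inner calls, a phase stays in the states $\mathsf R_i,\mathsf T_i,\mathsf B_i$ with a fixed $i$. In these states let $h$ and $g$ be the numbers of letters $\oo$ at the beginning of $S_i$ and of $S_{1-i}$. Rises, falls and completed calls do not change $2h+g$.

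Let $h_\nu$ be the value of $h$ at the beginning of phase $\nu=0,1,\dots$. At the closing step of the phase, $h=0$ and $g\ge1$, and this value of $g$ becomes $h_{\nu+1}$. Therefore
\begin{equation}\label{double}
h_{\nu+1}\ge\max(1,2h_\nu).
\end{equation}
If $h>n$ at some moment, a large call is reached within three steps, unless the sequence ends. So, apart from these last steps, $h\le n$. By \eqref{double} there are at most $\log_2n+3$ phases, and the numbers $h_\nu$ of the completed phases have sum $O(n)$.

A phase contains at most $n$ rises and $n$ falls, and hence $O(n5^n)$ steps. During a phase the heights move by $O(n)$, and the net change over a completed phase is at most $2h_\nu+1$. Summing over the phases gives both assertions.
\end{proof}

\subsection{Pseudo-runs}
We now fix $b$, so large that Lemma \ref{arc} holds and $b\ge\max(C_1,4^{2C_1+4})$. Then we fix $\eta\in(0,10^{-5})$ such that the first component $u_1$ of $u$ differs by less than $1/4$ from $u_1(s^\pm)$ on the balls of radius $2\eta$ about $s^\pm$. Note that $u_1(s^-)=0$ and $u_1(s^+)=1$.

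\begin{defi}
A \emph{pseudo-run} is a sequence $(\kappa_t,z_t)_{t\in\Z}$ with $z_t\in\R^\mu$ and $\dist(z_t,K_{\kappa_t})\le\eta$. Its \emph{errors} are $\varepsilon_t=|z_{t+1}-g_{\kappa_t}z_t|$. We write $x_t$ and $s_t$ for the register and the parameter of $z_t$.
\end{defi}

\begin{lem}\label{shadow}
Suppose that $T$ consecutive steps of a pseudo-run contain no reset and have errors at most $\varepsilon$, and that along them the height of each stack varies by at most $H$. If $T4^H\varepsilon\le\eta$, their instructions form an admissible sequence.
\end{lem}

\begin{proof}
The control states of consecutive instructions match, because they are integers. The remaining conditions concern the three stacks separately, so consider one of them, with coordinate $y_t$. Choose a time $t_*$ at which its height is least, and a word $y^*$ within $\eta$ of $y_{t_*}$. Define $y_t^*$ by applying the affine maps of the instructions to $y^*$ without error, forwards and backwards from $t_*$. The linear part of the map between two times is $4^{-k}$, where $k$ is the gain of height. Hence
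$$
|y_t-y_t^*|\le\eta+T4^H\varepsilon\le2\eta .
$$

Let $P_t$ be the set of words which $\kappa_t$ allows on this stack, and let $P_t'$ be its image under the instruction. Then $y_t^*$ is within $3\eta$ of $P_t$, and $y_{t+1}^*$ is within $48\eta$ of $P_t'$. Membership of $P_t$ or $P_t'$ depends only on the first four letters, and words which differ in one of these are more than $10^{-3}>48\eta$ apart. So if one of $y_t^*,y_{t+1}^*$ is a word, then $y_t^*\in P_t$ and both are words. The lemma follows by induction from $t_*$ in both directions.
\end{proof}

\begin{pro}\label{detect}
There are constants $J_0$ and $C_2$ such that the following holds for $J\ge J_0$. Suppose that the $b^J$ steps of a pseudo-run from time $t$ on contain no reset and have errors at most $b^{-20J}$. Then
$$
\dist(s_t,\Gamma)\le C_2b^{-J}.
$$
If these steps form a run, with parameter $s$, then one of its configurations is within $C_24^{-J}$ of $z_s$.
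\end{pro}

\begin{proof}
Consider the longest initial part of these steps on which the heights stay within $C_1J+2$ of their initial values. It is admissible by Lemma \ref{shadow}, since $4^{2C_1J+4}\le b^J$ and $b^{-18J}\le\eta$ for large $J$. One step changes a height by at most $2$, and $C_1^J\le b^J$. So by Lemma \ref{forced} this part contains a test of depth $J$, from a time $t_1$ to a time $t_2$.

Let us estimate the effect of the errors on the pair $(x,s)$. The map from an intermediate time to $t_2$ is obtained by undoing the instructions pending at that time, and then performing those pending at $t_2$. It is therefore a product of at most $16J$ affine maps, each with Lipschitz constant at most $b$. So the errors together change $x_{t_2}$ by at most $b^Jb^{16J}b^{-20J}\le1$. By \eqref{test},
$$
s_{t_1}+b^{-2J}x_{t_1}=f_{a_1}\cdots f_{a_J}(x'),\qquad|x'-x_{t_2}|\le1 .
$$
Both $x_{t_1}$ and $x_{t_2}$ have norm at most $\rho+\eta$, and $f_{a_1}\cdots f_{a_J}(0)\in\Gamma$. Thus $\dist(s_{t_1},\Gamma)\le Cb^{-J}$. Since $|s_t-s_{t_1}|\le b^{-19J}$, the first assertion follows.

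In a run, consider the moment just after the $J$-th rise of the call of type $0$ which begins the test. The state is $\mathsf O_1^+$, each stack begins with at least $J$ letters $\oo$, and $|x|\le\rho b^{-J}$. This proves the second assertion.
\end{proof}

In particular, a run without reset which is indexed by $\Z$ has its parameter $s$ in $\Gamma$. It passes arbitrarily close to $z_s$ at arbitrarily large positive and negative times. The next estimate is the one which separates the Aubry classes.

\begin{pro}\label{lyap}
There is $a_0>0$ such that a periodic pseudo-run with $a=\sum\varepsilon_t^2\le a_0$ contains no reset and satisfies
$$
\sum|u(s_{t+1})-u(s_t)|\le Ca .
$$
Here the sums are taken over one period.
\end{pro}

\begin{proof}
Assume $a\le\eta^2$. Let $\nu$ be the number of resets in a period, and put $\delta_t=\dist(s_t,\Gamma)$. If $\delta_t>0$, let $J(t)$ be the least $J\ge J_0$ with $\delta_t>C_2b^{-J}$. Then $\delta_t\le Cb^{-J(t)}$.

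Suppose that $J(t)=J$. By Proposition \ref{detect}, one of the $b^J$ steps from $t$ on is a reset or has error larger than $b^{-20J}$. A period contains at most $\nu+b^{40J}a$ such steps. So $J(t)=J$ for at most $b^J(\nu+b^{40J}a)$ times $t$ in a period, and
$$
\sum\delta_t^{42}\le C\sum_{J\ge J_0}b^{-41J}\big(\nu+b^{40J}a\big)\le C(a+\nu).
$$

If $\kappa_t$ is not a reset, then $|s_{t+1}-s_t|\le\varepsilon_t$, and Lemma \ref{whitney} gives
$$
|u(s_{t+1})-u(s_t)|\le C\varepsilon_t(\delta_t+\varepsilon_t)^{21}.
$$
By the Cauchy--Schwarz inequality, the sum of these terms is at most $C\sqrt{a(a+\nu)}$. On the other hand, each reset lowers $u_1$ by at least $1/2$. Since the pseudo-run is periodic, $\nu/2\le C\sqrt{a(a+\nu)}$. For small $a$ this forces $\nu=0$, and the bound becomes $Ca$.
\end{proof}

\section{The Aubry classes of an analytic flow}

\subsection{The flow}
The cancellations in Lemma \ref{call} must be exact, whereas the conditions $z\in K_\kappa$ need only be enforced up to $\eta$. We obtain the former from a flat bundle and the latter from an open condition. Both are compatible with analyticity. We use the fact that, on a closed analytic manifold, analytic functions and vector fields are dense among the smooth ones \cite{Gr}.

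Let $S$ be a closed oriented analytic surface with one handle for each instruction, and let $Q\subset S$ be a disc. Choose loops $\lambda_\kappa$ based in $Q$, one through each handle, which are sent to free generators by a homomorphism of $\pi_1(S)$ onto a free group. An affine map of $\R^\mu$ acts linearly on $\R^\mu\times\R$. Hence it acts analytically on the sphere of rays, which contains $\R^\mu$ as an open hemisphere. So there is an analytic flat bundle $Y\to S$ with this sphere as fibre, trivialized over $Q$, in which parallel transport along $\lambda_\kappa$ is $g_\kappa$.

Choose disjoint rectangles $H_\kappa\subset Q$ and an orientation-preserving horseshoe map of their union into $Q$. We require its maximal invariant set to lie in the interior of the rectangles and to be conjugate to the full shift on the instructions. This map is the restriction of the time-one map of a smooth $1$-periodic vector field on $S$, under which the points of $H_\kappa$ travel along paths homotopic to $\lambda_\kappa$. To see this, shrink the rectangles, carry them one at a time along the loops, expand them to their final positions, and extend the isotopy to $S$.

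Replace this vector field by a $C^1$-close analytic one, with time-one map $\varphi$. The horseshoe persists as a set $\mathcal H$, and the homotopy classes of the paths do not change. The horizontal lift defines an analytic vector field $X_0$ on $\T\times Y$, with $\dot\theta=1$ for the coordinate $\theta\in\T=\R/\Z$. Its return map $\Phi_0$ to $\{\theta=0\}$ satisfies
$$
\Phi_0(\xi,z)=(\varphi(\xi),g_\kappa z),\qquad\xi\in H_\kappa,\ z\in\R^\mu .
$$
Put
$$
Z=\bigcup_\kappa(\mathcal H\cap H_\kappa)\times K_\kappa,\qquad
U=\bigcup_\kappa\mathrm{int}\,H_\kappa\times\{z:\dist(z,K_\kappa)<\eta\}.
$$
The set $Z\subset Y$ is compact, and $U$ is an open neighbourhood of it.

We add a coordinate $r\in\R/10\Z$ which records, irreversibly, any departure from $U$. Let $\chi:Y\to[0,1]$ be smooth, equal to $0$ on $Z$ and to $1$ outside $U$. Let $\beta\ge0$ be smooth, with support in $(0,1)$ and a large integral. Along the arc of $X_0$ which starts at $(0,y)$, for $0\le\theta\le1$ and $-1\le r\le4$, put
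$$
\dot r=\beta(\theta)\big[-(1-\chi(y))\,r(r-1)(r-3)+\chi(y)(3-r)\big],
$$
and extend this smoothly to all $r$. Let $I_0=[-\frac14,\frac14]$. The resulting return maps $\psi_y$ of the circle have the following properties:
\begin{enumerate}
\item[(a)] every $\psi_y$ maps each of $[-1,4]$ and $[2,4]$ into its interior;
\item[(b)] if $y\notin U$, then $\psi_y([-1,4])\subset(2,4)$;
\item[(c)] if $y\in Z$, then $\psi_y(I_0)\subset\mathrm{int}\,I_0$ and $|\psi_y'|<1$ on $I_0$.
\end{enumerate}
These conditions are $C^1$-open. So they remain true when $\dot r$ is replaced by a close analytic function of $(\theta,y,r)$.

We have obtained an analytic vector field $X$ on the closed connected manifold
$$
M=\T\times Y\times\R/10\Z,
$$
with $\dot\theta=1$ and return map $\Phi(y,r)=(\Phi_0(y),\psi_y(r))$. We identify $Y\times\R/10\Z$ with the section $\{\theta=0\}$.

Every sequence $(\kappa_t,z_t)_{t\in\Z}$ with $z_t\in K_{\kappa_t}$ has a \emph{lift} $p_t=(\xi_t,z_t,r_t)\in Z\times I_0$. Here $\xi_t$ is the orbit in $\mathcal H$ with itinerary $(\kappa_t)$, and $r_t$ is the solution of $r_{t+1}=\psi_{(\xi_t,z_t)}(r_t)$ in $I_0$, which exists and is unique by (c). The lift has the following properties:
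\begin{itemize}
\item it is periodic if the sequence is periodic;
\item the distance from $\Phi(p_t)$ to $p_{t+1}$ is at most $C\varepsilon_t$, and the orbits of $\Phi$ in $Z\times I_0$ are exactly the lifts of runs;
\item if two sequences agree for $|t|\le T$, the distance between their points $p_0$ tends to zero as $T\to\infty$.
\end{itemize}
The last property follows from the coding of $\mathcal H$ and the contraction in (c).

\subsection{Loops of small action}
Let $E\subset[0,1]^m$ be compact and non-empty. Let $Z_E$ be the part of $Z$ where $s\in\gamma(E)$, and let $\tilde Z_E\subset M$ be the union of the arcs of $X$ of duration one which start in $Z_E\times I_0$. For any Riemannian metric on $M$, consider
\begin{equation}\label{ell}
\ell(p,v)=\frac12|v-X(p)|^2+W(p),\qquad W\in C^\infty(M),\quad W\ge0,\quad W|_{\tilde Z_E}=0,
\end{equation}
at the cohomology class zero. By Lemma \ref{exist} there is a forward orbit of $X$ on which $\ell$ vanishes. As $\ell\ge0$, we have $\alpha(0)=0$. We write $\A$ and $d$ for $\A(0)$ and $d_0$.

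By a \emph{loop} we mean a closed curve of period at least one. We use the following standard facts, see \cite{Fa}. A point belongs to $\A$ if and only if it is a limit of points lying on loops whose actions tend to zero. For $p,p'\in\A$, the number $d(p,p')$ is the infimum of the actions of loops through $p$ and $p'$. It is enough here that the loops pass through points tending to $p$ and $p'$. Finally, $d$ is Lipschitz.

\begin{lem}\label{dict}
$(1)$ Let $(\kappa_t,z_t)$ be a periodic pseudo-run with $z_t\in K_{\kappa_t}$ and $s_t\in\gamma(E)$. There is a loop of action at most $C\sum\varepsilon_t^2$ through the points of its lift.

$(2)$ A loop of sufficiently small action $a$ which meets $Z\times I_0$ determines a periodic pseudo-run with $\sum\varepsilon_t^2\le Ca$. For each point $(\xi,z,r)\in Z\times I_0$ on the loop there is a time $t$ with $\xi\in H_{\kappa_t}$ and $|z_t-z|\le C\sqrt a$.
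\end{lem}

\begin{proof}
(1) Follow the arc of $X$ from $p_t$, and modify it by $O(\varepsilon_t)$ in the $C^1$ norm so that it ends at $p_{t+1}$. The original arc lies in $\tilde Z_E$, where $W$ vanishes together with its differential. So the new arc has action $O(\varepsilon_t^2)$.

(2) By Gronwall's inequality, on a time interval of length at most $3$ the loop stays within $C\sqrt{a'}$ of an orbit of $X$, where $a'$ is its action on that interval. In particular $\theta$ advances by about one per unit of time. Parametrize the loop by $\R$, lift $\theta$ to $\R$, and let $p_t=(y_t,r_t)$ be the point at which $\theta$ first reaches the integer $t$. The sequence $p_t$ is periodic, and
$$
\sum\dist(\Phi(p_t),p_{t+1})^2\le Ca .
$$
Any point at which the loop meets the section is within $C\sqrt a$ of some $p_t$.

One of the $r_t$ is therefore close to $I_0$. For small $a$, property (a) shows that all $r_t$ lie in $[-1,4]$. None of them lies in $[2,4]$, for then all of them would, by (a) and periodicity. Now (b) shows that $y_t\in U$ for every $t$. Thus $y_t=(\xi_t,z_t)$ with $\xi_t\in H_{\kappa_t}$ and $\dist(z_t,K_{\kappa_t})<\eta$, and $(\kappa_t,z_t)$ is the required pseudo-run.
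\end{proof}

\subsection{The Aubry classes}
For $\tau\in[0,1]^m$, let $\mathcal P_\tau$ be the set of points $p_0$ in the lifts of the runs, indexed by $\Z$ and without reset, whose configuration at time $0$ is $z_{\gamma(\tau)}$. This set is not empty. Indeed, by Proposition \ref{detect} the run of Lemma \ref{exist} returns arbitrarily close to $z_{\gamma(\tau)}$ at arbitrarily late times, and we can take a limit of its translates by these times.

\begin{pro}\label{classes}
For the Lagrangian \eqref{ell}, one has $\mathcal P_\tau\subset\A$ for all $\tau\in E$. If $\tau,\tau'\in E$, $p\in\mathcal P_\tau$ and $p'\in\mathcal P_{\tau'}$, then
\begin{equation}\label{twosided}
C^{-1}|\tau-\tau'|\le d(p,p')\le C|\tau-\tau'|^{2/D}.
\end{equation}
Hence $E$ is homeomorphic to a subset of the quotient Aubry set. If $W$ vanishes only on $\tilde Z_E$, this subset is the whole quotient.
\end{pro}

\begin{proof}
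Put $s=\gamma(\tau)$ and $s'=\gamma(\tau')$. By Proposition \ref{detect}, the run of $p$ has segments, reaching arbitrarily far into the past and the future, whose two ends are arbitrarily close to $z_s$. The same holds for $p'$ and $z_{s'}$. Join one segment of each kind, and repeat the result periodically. This pseudo-run has at most two non-zero errors in a period, each at most $|s-s'|+o(1)$, and its lift passes within $o(1)$ of $p$ and of $p'$. By Lemma \ref{dict}(1) we get loops of action at most $C|s-s'|^2+o(1)$. With $p=p'$ this shows that $p\in\A$. In general it gives the upper bound in \eqref{twosided}, by \eqref{snow}.

For the lower bound we may assume that $d(p,p')$ is small. Take a loop of small action $a$ through $p$ and $p'$. Lemma \ref{dict}(2) gives a periodic pseudo-run with $|s_t-s|\le C\sqrt a$ and $|s_{t'}-s'|\le C\sqrt a$ for some times $t,t'$. Since $Du$ vanishes on $\Gamma$, the values $u(s_t)$ and $u(s_{t'})$ are within $Ca$ of $\tau$ and $\tau'$. Proposition \ref{lyap} now gives $|\tau-\tau'|\le Ca$.

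So $\mathcal P_\tau$ lies in a single Aubry class, and the map sending $\tau\in E$ to this class is continuous and injective.

Finally, assume that $W$ vanishes only on $\tilde Z_E$, and let $p\in\A$. Loops through $p$ whose actions tend to zero converge, on bounded time intervals, to the orbit of $p$ under $X$. Hence this orbit lies in the Aubry class of $p$, and $W$ vanishes on it. Looking at its points with $\theta=1/2$, we see that it meets the section only in $Z_E\times I_0$. It is therefore the lift of a run. This run has no reset, by Lemma \ref{dict}(2) and Proposition \ref{lyap}. If its parameter is $\gamma(\tau)$, then by Proposition \ref{detect} the orbit accumulates on a point of $\mathcal P_\tau$. As $d$ is continuous, this point is in the class of $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Take $E=[0,1]^m$ and $W=0$, so that $\ell=L_X$. Consider a run which arrives at $z_{s^+}$ at time $0$ after an infinite past without reset, performs the reset, and then continues from $z_{s^-}$ as in Lemma \ref{exist}. Such a past exists because $\mathcal P_{(1,0,\dots,0)}$ is not empty. Let $p^*$ be the point $p_0$ of the lift.

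A loop of small action through $p^*$ would give, by Lemma \ref{dict}(2), a periodic pseudo-run which contains a reset and has small $\sum\varepsilon_t^2$. This contradicts Proposition \ref{lyap}. Hence $p^*\notin\A$.

On the other hand, take a long segment of this run which begins close to $z_{s^+}$ and ends close to $z_{s^-}$. Since $\Gamma$ is connected, there is a finite sequence of points of $\Gamma$ which goes from $s^-$ to $s^+$ by arbitrarily small steps. For each point $s$ of this sequence, append a segment of a run which begins and ends close to $z_s$. We obtain periodic pseudo-runs with uniformly small errors, whose lifts pass arbitrarily close to $p^*$. So $p^*$ is chain recurrent.
\end{proof}

\section{Mechanical systems on the torus}

We use two classical theorems. By Nash \cite{Na}, a closed analytic Riemannian manifold has an analytic isometric embedding in a Euclidean space. By Cartan's Theorems A and B \cite{Ca}, a closed analytic submanifold of $\T^n$ is the common zero set of finitely many analytic functions whose differentials span its conormal bundle, and every analytic function on it extends analytically to $\T^n$.

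\begin{lem}\label{embed}
There are an analytic embedding of $M$ in a flat torus $\T^n=\R^n/\Z^n$ and analytic functions $w,W_0$ on $\T^n$ with the following properties. The vector field $\hat X=2e_1+\nabla w$ coincides with $X$ on $M$. The function $W_0$ vanishes on $M$, and $W_0\ge C^{-1}\dist(\cdot,M)^2$.
\end{lem}

\begin{proof}
Let $g_0$ be an analytic metric on $M$. Define a new one by
$$
g'(v,v)=d\theta(v)^2+g_0\big(v-d\theta(v)X,\,v-d\theta(v)X\big),
$$
and embed $(M,g')$ analytically and isometrically in a Euclidean space. Map each coordinate axis of this space, by arc length, onto a line of irrational slope in a copy of $\T^2$. Since $M$ is compact, we obtain an isometric embedding of $(M,g')$ in a flat torus. Adding $\theta$ as a first coordinate gives an embedding in $\T^n$, with induced metric $g=d\theta^2+g'$.

For $v$ tangent to $M$ we have $g(X,v)=2\,d\theta(v)=\langle2e_1,v\rangle$. Thus $X-2e_1$ is an analytic normal field along $M$. Let $w_1,\dots,w_k$ be analytic functions which define $M$ and whose gradients span its normal bundle. Write $X-2e_1=\sum c_i\nabla w_i$ on $M$, choosing the solution $(c_i)$ of least norm, which is analytic. Extend the $c_i$ analytically to $\T^n$. Then $w=\sum c_iw_i$ and $W_0=\sum w_i^2$ have the required properties.
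\end{proof}

Give $M$ the induced metric, and let $W$ be as in \eqref{ell}. Let $\pi$ be the nearest-point projection of a tubular neighbourhood onto $M$. Choose a smooth function $\hat W\ge0$ on $\T^n$ equal to $W\circ\pi$ near $M$, with $\hat W=0$ if $W=0$. Put
\begin{equation}\label{potential}
V=\frac12|\hat X|^2+W_0+\hat W,\qquad c=(2,0,\dots,0).
\end{equation}

\begin{lem}\label{transfer}
For the Lagrangian \eqref{mechL} with the potential \eqref{potential}, the space $\bar\A(c)$ is homeomorphic to the quotient Aubry set of $\ell$.
\end{lem}

\begin{proof}
The $1$-form $\eta_c=\langle\hat X,dx\rangle$ is closed and has class $c$, and
$$
\hat\ell:=L-\eta_c=\frac12|\dot x-\hat X(x)|^2+W_0(x)+\hat W(x)\ge0 .
$$
On $TM$ this function equals $\ell$. Hence $\alpha(c)=0$, $\A\subset\A(c)$, and $d_c\le d$ on $\A$.

A loop of small $\hat\ell$-action stays close to $M$. Indeed, on each time interval of length one it is close to an orbit of $\hat X$. If it reached a point at a given distance from $M$, it would spend a definite time in a region where $W_0$ is bounded below. In particular $\A(c)\subset M$.

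Near $M$ we have $|D\pi(x)\hat X(x)-X(\pi x)|\le C\dist(x,M)$, and therefore
$$
\ell(\pi x,D\pi(x)\dot x)\le C\hat\ell(x,\dot x).
$$
So projecting a loop of small action to $M$ multiplies its action by at most $C$. It follows that $\A(c)=\A$, and that $d\le Cd_c$ whenever $d_c$ is small. The two pseudo-metrics thus have the same classes and define the same topology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $E=[0,1]^m$ and $W=0$. The potential \eqref{potential} is then analytic. By Proposition \ref{classes} and Lemma \ref{transfer}, $\bar\A(c)$ contains a copy of $[0,1]^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Clearly (3) implies (2). A quotient Aubry set is a Lipschitz image of a compact subset of a manifold. So it has finite Hausdorff dimension, and hence finite topological dimension \cite{HW}. Thus (2) implies (1).

Assume (1). By the Menger--N\"obeling theorem \cite{HW}, we may regard $E$ as a compact subset of some cube $[0,1]^m$. Choose a smooth function $W\ge0$ on $M$ whose zero set is exactly the compact set $\tilde Z_E$. By Proposition \ref{classes}, the quotient Aubry set of $\ell$ is homeomorphic to $E$. By Lemma \ref{transfer}, the same is true of $\bar\A(c)$ for the smooth potential \eqref{potential}. This proves (3).
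\end{proof}

\end{document}
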